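# Absolutely minimal Lipschitz extensions exist for vector-valued maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every Lipschitz map from a closed subset of a Hilbert space into a Hilbert space has an absolutely minimal Lipschitz extension. This answers a question of Naor and Sheffield. The same holds for maps from a separable normed space into a dual Banach space, provided some Lipschitz extension exists. We also construct vector-valued absolute minimizers of $\operatorname{ess\,sup}\|Du\|$ for the operator and Frobenius norms, and we solve Le Gruyer's existence problem for absolutely minimal $C^{1,1}$ extensions.

## 1. Introduction

Let $X,Y$ be real normed spaces, $A\subset X$ a nonempty closed set, and $f:A\to Y$ a Lipschitz map. A *competitor* for a Lipschitz map $u:X\to Y$ in an open set $V$ is a Lipschitz map equal to $u$ off $V$. Following [NS], a Lipschitz extension $u$ of $f$ is an *absolutely minimal Lipschitz extension* (AMLE) if
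$$\operatorname{Lip}(u,V)\le \operatorname{Lip}(v,V)$$
for every open $V\subset X\setminus A$ and every competitor $v$ in $V$.

### Previous results

For $Y=\mathbb R$ the notion is due to Aronsson [Ar]. Existence on length spaces was proved by Mil'man [Mi], and, under separability or compactness assumptions, by Juutinen [Ju] and Le Gruyer [LG1]. Uniqueness is due to Jensen [Je] in $\mathbb R^n$ and to Peres, Schramm, Sheffield and Wilson [PSSW] in general. All these proofs use the order of $\mathbb R$.

Much less was known for other targets.

- Naor and Sheffield [NS] treated metric trees, and noted that $\ell_\infty$ can be handled coordinatewise. They asked whether Kirszbraun's theorem has an AMLE version [NS, Question 2]. They also described the analogous problem for extension theorems with a loss in the constant as wide open.
- Sheffield and Smart [SS] introduced the stronger notion of a *tight* extension. They proved existence and uniqueness on finite graphs and studied smooth examples.
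- Hirn and Le Gruyer [HL] constructed quasi-AMLEs, which satisfy the definition up to an error on a restricted family of open sets.
- For $C^{1,1}$ extension of $1$-jets, Le Gruyer and Phan [LP] proved existence for finite $A$ and stated the infinite case as an open problem.
- For supremal functionals of maps $\mathbb R^n\to\mathbb R^m$, Barron, Jensen and Wang [BJW] proved existence of absolute minimizers when $\min(n,m)=1$. In the vectorial case, Carano, Katzourakis and Moser [CKM] construct maps that are minimal under variations compactly supported in $V$. They point out that these are not absolute minimizers.

To my knowledge, existence of AMLEs was open even for $X=Y=\mathbb R^2$.

### New results

**Theorem 1.** *Let $X,Y$ be arbitrary Hilbert spaces. Every Lipschitz map $f:A\to Y$ has an AMLE. Equivalently, it has a Lipschitz extension $u$ with*
$$\operatorname{Lip}(u,V)=\operatorname{Lip}(u,\partial V)\quad\text{for every open }V\subset X\setminus A.$$

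**Theorem 2.** *Let $X$ be a separable normed space and $Y$ a dual Banach space. If $f:A\to Y$ has a Lipschitz extension to $X$, then it has an AMLE $u$.*

*In particular, if all Lipschitz maps from subsets of $X$ into $Y$ extend with loss at most a factor $K$, then $\operatorname{Lip}(u,V)\le K\operatorname{Lip}(u,\partial V)$ for every open $V\subset X\setminus A$.*

The last inequality is the one proposed in [NS]. It applies, for example, to maps from $L_p[0,1]$ to $L_q[0,1]$ with $1<q\le2\le p<\infty$ [NPSS].

Next fix norms on $X=\mathbb R^n$ and $Y=\mathbb R^m$. A norm $\|\cdot\|$ on $m\times n$ matrices is a *crossnorm* if it dominates the operator norm and equals it on matrices of rank one. Examples are all operator norms, the Frobenius norm, and all Schatten norms. Put
$$E(u,V)=\operatorname*{ess\,sup}_V\|Du\|.$$
Call $u$ *minimal in $V$* if $E(u,V)\le E(v,V)$ for all competitors $v$ in $V$. As in [AK], an *absolute minimizer* in $\Omega$ is a map that is minimal in every open $V\Subset\Omega$.

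**Theorem 3.** *Let $n,m\ge2$, let $\|\cdot\|$ be a crossnorm, let $\Omega\subsetneq\mathbb R^n$ be open, and let $g:\mathbb R^n\to\mathbb R^m$ be Lipschitz. Consider Lipschitz maps $u$ equal to $g$ off $\Omega$.*

*(a) For every $L>E(g,\Omega)$ and $\varepsilon>0$ there is an absolute minimizer $u$ with $E(u,\Omega)=L$ and $|u-g|\le\varepsilon$.*

*(b) There is a map $u$ with $E(u,V)\le E(v,\Omega\cap\operatorname{int}\overline V)$ for every open $V\subset\Omega$ and every competitor $v$ in $V$. Thus $u$ is minimal in $\Omega$ and in every open $V\subset\Omega$ for which $\Omega\cap\partial V$ is a null set.*

*(c) For the Euclidean operator norm, there is a map $u$ that is minimal in every open $V\subset\Omega$. If $\Omega$ is connected, such maps are residual among the maps minimal in $\Omega$, in the topology of locally uniform convergence.*

Finally, for $F:\mathbb R^n\to\mathbb R$ with Lipschitz gradient, put
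$$\Gamma^1(F,S)=\min\{\operatorname{Lip}(\nabla H,\mathbb R^n): H=F\text{ and }\nabla H=\nabla F\text{ on }S\}.$$
By [LG2], this is Le Gruyer's Lipschitz constant of the $1$-field of $F$ on $S$.

**Theorem 4.** *Let $n\ge2$ and let $A\subset\mathbb R^n$ be nonempty and closed. Every $1$-field on $A$ that has a $C^{1,1}$ extension has one, $F$, with $\operatorname{Lip}(\nabla F,\mathbb R^n)=\Gamma^1(F,A)$ and*
$$\Gamma^1(F,V)=\Gamma^1(F,\partial V)\quad\text{for every open }V\subset\mathbb R^n\setminus A.$$

### Method and scope

Where a minimizer stretches less than it is allowed to, we use up the slack in such a way that it cannot be recovered locally. This gives a unique continuation property (Proposition 10): an improvement that starts anywhere must spread over a whole component of the slack region. A separate argument arranges that no whole component can be improved.

The extensions obtained are rough and in general far from unique, as Theorem 3 shows. I do not settle existence or uniqueness of tight extensions. For general crossnorms, I do not know whether a single map can be minimal in every open subset of $\Omega$.

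If $\dim Y\le1$, Theorems 1 and 2 are known [Mi, PSSW]. If $\dim X\le1$, interpolate affinely on bounded complementary intervals and by constants on unbounded ones. **From now on $\dim X,\dim Y\ge2$.**

## 2. Framework

We treat three settings together.

- **(L)** $X$ is a separable normed space or a Hilbert space, and $Y$ is a dual space. A *map* is a Lipschitz map $X\to Y$. The number $E(u,V)$ is the least $L$ such that $u$ is $L$-Lipschitz on every segment in $V$, and $\|\cdot\|$ is the operator norm.
- **(C)** This is the setting of Theorem 3.
- **(J)** $X=Y=\mathbb R^n$ is Euclidean. A map is a Lipschitz gradient $u=\nabla F$ together with its potential $F$, and $E$ is as in (L).

In (J), two maps *agree* on a set if both their values and their potentials coincide there. The notation $\{u\ne v\}$ always refers to values. The *Euclidean case* means (J), or (L) with $X,Y$ finite-dimensional Euclidean spaces.

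Competitors and minimality are defined as above. A map is *strict* on an open set $G$ if each point of $G$ has a neighbourhood $B$ with $E(u,B)<1$. We use three elementary facts.

**(E1)** The functional $E(\cdot,V)$ is a seminorm, and $E(u,\bigcup V_i)=\sup_i E(u,V_i)$. The map $u$ is $E(u,V)$-Lipschitz on segments in $V$.

**(E2) Gluing.** Let $V_i$ be disjoint open sets. Let $v_i$ agree with $u$ on $\partial V_i$, with $\sup_i E(v_i,V_i)<\infty$. Put $v=v_i$ on $V_i$ and $v=u$ elsewhere. Then $v$ is a map, and for every open $O$,
$$E(v,O)\le\max\{E(u,O),\ \sup_i E(v_i,V_i\cap O)\}.$$

To see this, split a segment at its first and last points outside $\bigcup V_i$. In (C), use also that $Dv=Du$ almost everywhere on $\{u=v\}$. In (J), the potentials differ by $O(\operatorname{dist}(\cdot,X\setminus\bigcup V_i)^2)$, so the glued potential has the glued gradient. The same splitting gives, in (L),
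$$\operatorname{Lip}(u,V)=\max\{E(u,V),\operatorname{Lip}(u,\partial V)\}.\tag{1}$$

**(E3) Compactness.** If $\Omega\ne X$, the maps that agree with $g$ off $\Omega$ and satisfy $E(u,\Omega)\le L$ form a compact convex set. Each $E(\cdot,V)$ is lower semicontinuous on it.

Here the topology is pointwise weak-$*$ convergence, and compactness follows from the theorems of Alaoglu and Tychonoff. In finite dimensions it is the topology of locally uniform convergence.

Finally, we can always make a competitor differ from $u$ in a given nonempty open subset of $V$, by *adding a bump* with arbitrarily small Lipschitz constant.

## 3. Two rigid shapes

In this section the target may be any normed space. We call $v$ a *$\theta$-relaxation* of $u$ on a set $S$ if $v$ is continuous on $S$ and $\theta$-Lipschitz on every segment contained in
$$W=\{x\in S:v(x)\ne u(x)\}.$$

**Lemma 5.** *Let $v$ be a $\theta$-relaxation of a Lipschitz map $u$ on $S$, and let $a^*$ be a linear functional of norm one. Suppose that $a^*u$ increases at rate greater than $\theta$ along a unit-speed polygonal path in $S$. If $v=u$ at both ends of the path, then $v=u$ along the whole path.*

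*Proof.* On a maximal parameter interval where $v\neq u$, the function $a^*(u-v)$ would be strictly increasing and would vanish at both ends. ∎

The first shape is a needle: a region filled by U-shaped curves along which $u$ is stretched.

**Lemma 6.** *Let $t,\tau$ be smooth functions on a plane $\Pi\subset X$, with $d\tau\ne0$. Suppose that $P=\{\tau\ge0,\ t\le T\}$ is compact and lies in the relative interior of $S\subset\Pi$. Let $e(x)$ be a unit vector in $\ker d\tau(x)$. Suppose that $u$ is $C^1$ near $P$ and*
$$|Du(x)e(x)|>\theta\quad\text{on }P.$$
*If $v$ is a $\theta$-relaxation of $u$ on $S$ and $W$ meets $P$, then $\overline W$ meets $P\cap\{t=T\}$.*

*Proof.* Let $x_0$ maximize $\tau$ on $\overline W\cap P$, and suppose $t(x_0)<T$. Write $e=e(x_0)$. Choose $a^*$ of norm one with $a^*Du(x_0)e>\theta$, and a vector $\xi$ parallel to $\Pi$ with $d\tau(x_0)\xi>0$. Take $\xi$ so short that
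$$a^*Du(x_0)(e\pm\xi)>\theta|e\pm\xi|.$$

For small $r>0$, the points $x_\pm=x_0\pm re+r\xi$ satisfy $\tau(x_\pm)>\tau(x_0)$ and $t(x_\pm)<T$. Hence they lie in $P\setminus W$. If $r$ is small and $x\in\Pi$ is close enough to $x_0$, Lemma 5 applies to the path $x_-\to x\to x_+$ and gives $x\notin W$. This contradicts $x_0\in\overline W$. ∎

The second shape is a folded sheet. A map on a planar rectangle $S$ is *piecewise $s$-isometric* if finitely many lines cut $S$ into closed convex cells, on each of which $|u(x)-u(x')|=s|x-x'|$.

**Lemma 7.** *Suppose both norms are Euclidean, $u$ is piecewise $s$-isometric on $S$, and $v$ is a $\theta$-relaxation of $u$ on $S$ with $\theta<s$. Then either $v=u$ on $S$, or $v$ is $\theta$-Lipschitz on $S$.*

*Proof.* Let $Z=S\setminus W$. If $Z$ is finite, then $v$ is $\theta$-Lipschitz. Otherwise some cell $Q$ contains distinct points $a,b\in Z$.

On $Q$ the map $u$ is an affine similarity. Apply Lemma 5 with the functional in the direction of $u(b)-u(a)$. It shows that $Z$ contains every $x\in Q$ for which $x-a$ and $b-x$ make angles less than $\arccos(\theta/s)$ with $b-a$. In particular, $Z$ contains a disc in $Q$.

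Suppose a closed disc in $\operatorname{int}Q$ lies in $Z$. For $x$ just outside the disc, apply the same argument with $a,b$ the two points where the tangents from $x$ touch it. This shows that a larger concentric disc lies in $Z$. Hence every disc in $\operatorname{int}Q$ centred at an interior point of $Z$ lies in $Z$. By connectedness, $Q\subset Z$.

Every cell sharing an edge with $Q$ now contains two points of $Z$. Repeating the argument gives $Z=S$. ∎

## 4. Inserting rigid shapes

Fix an open set $G\subsetneq X$ and a map $u$ that is strict on $G$. An *$\varepsilon$-modification* of $u$ along a compact set $K\subset G$ is a map $u'$ such that:

- $u'$ is strict on $G$ and $|u'-u|\le\varepsilon$;
- $u'$ agrees with $u$ off $G$ and outside the $\varepsilon$-neighbourhood of $K$.

**Lemma 8.** *In settings (L) and (C), let $u_i$ be locally Lipschitz on a fixed neighbourhood $O$ of $K$. Suppose $E(u_i,O)\le s<1$ and $u_i\to u$ uniformly on $K$. Then for every $\varepsilon>0$ and all large $i$, some $\varepsilon$-modification of $u$ along $K$ equals $u_i$ near $K$.*

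*Proof.* Let $d=\operatorname{dist}(\cdot,K)$. Increasing $s$ if necessary, choose $r<\varepsilon/4$ such that $O'=\{d<2r\}\subset O\cap G$ and $E(u,O')\le s$. On $O'$ we have $|u_i-u|\le2d+\varepsilon_i$, where $\varepsilon_i\to0$. Put
$$\chi=\min\{1,\Lambda^{-1}\log_+(r/d)\},\qquad u'=u+\chi\,(u_i-u).$$
Then $\chi=1$ where $d\le re^{-\Lambda}$ and $\chi=0$ where $d\ge r$. The local Lipschitz constant of $\chi$ is at most $1/(\Lambda d)$. The product rule gives
$$E(u',O')\le s+\frac2\Lambda+\frac{\varepsilon_ie^\Lambda}{\Lambda r}.$$
Choose first $\Lambda$ and then $i$ large. ∎

Call a pair $(p,q)$ *short* if $0<6|p-q|<\operatorname{dist}(p,X\setminus G)$. Let $0<\delta<1$. We say that a map $\tilde u$ *passes the test* $(p,q,\delta)$ if the following holds whenever $\theta\le1-\delta$ and $v$ is a $\theta$-relaxation of $\tilde u$ on $G$ with $|v(p)-\tilde u(p)|\ge\delta$:

- **(T1)** $v\ne\tilde u$ at some point of $G\cap B(q,\delta)$;
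- **(T2)** in the Euclidean case, also $|v(p)-v(q)|\le(\theta+\delta)|p-q|$.

**Lemma 9.** *Let $u$ be strict on $G$, let $(p,q)$ be short, and let $\delta,\varepsilon\in(0,1)$. There are an $\varepsilon$-modification $u'$ of $u$ along $[p,q]$, a compact set $S$ in the $\varepsilon$-neighbourhood of $[p,q]$, and $\eta>0$ with the following property. Every map $\tilde u$ with $E(\tilde u,G)\le1$ and $|\tilde u-u'|\le\eta$ on $S$ passes the test $(p,q,\delta)$.*

*Proof.* The set $S\subset G$ will be a thin planar rectangle with $[p,q]$ in its relative interior. We make finitely many arbitrarily small modifications, and keep calling the result $u$.

Translate so that $p=0$ and $q=Te_1$, with $|e_1|=1$ and $T>0$. Choose $\ell\in X^*$ with $|\ell|=\ell(e_1)=1$, and a unit vector $e_2\in\ker\ell$. Let $\pi$ be a bounded projection onto $\Pi=\operatorname{span}(e_1,e_2)$, orthogonal in the Euclidean case.

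**A. Settings (L) and (C), outside the Euclidean case.** We build a needle. Step 2 uses the wiggling idea of holonomic approximation [EM], and Step 4 is a Nash twist [Na].

*Step 1: make $u$ depend on one variable.* The curve $t\mapsto u(te_1)$ is $s_0$-Lipschitz on $[0,T]$ for some $s_0<1$. Approximate it uniformly by smooth $s_0$-Lipschitz curves $\gamma:\mathbb R\to Y$. The derivative of $\gamma\circ\ell$ has rank at most one and norm at most $s_0$. By Lemma 8 we may assume that $u=\gamma\circ\ell$ near
$$S=\{te_1+ye_2:-h\le t\le T+h,\ |y|\le2h\},$$
for some small $h<\delta/2$.

*Step 2: make $Du$ small near a curve.* Put $\kappa=\delta/5$. Choose a smooth $2\pi$-periodic function $\beta\ge0$ of mean one that vanishes near the zeros of $\cos$ and satisfies $s_0\max\beta<1$. Set
$$\gamma_N(t)=\gamma\Big(\int_0^t\beta(Nr)\,dr\Big),\qquad c(t)=te_1+h\sin(Nt)\,e_2.$$
Then $\gamma_N\to\gamma$ uniformly. By Lemma 8 we may assume that $u=\gamma_N\circ\ell$ near $S$, with $N$ as large as we wish.

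Let $|\cdot|_2$ be the Euclidean norm on $\Pi$ for which $e_1,e_2$ are orthonormal. With $C$ independent of $N$,
$$|\gamma_N'(t)|\le C|\cos Nt|\le \frac C{hN}|c'(t)|_2.$$
For $x\in\Pi$ near the curve $c$, let $\varpi(x)$ be the parameter of the $|\cdot|_2$-nearest point of the curve. This function is smooth, and $|d\varpi|_2=1/|c'|_2$ on the curve.

The map $\gamma_N\circ\varpi\circ\pi$ equals $u$ on $K=c([0,T])$. On $K$ its derivative has rank at most one and norm $O(1/N)$. Fix $N$ large and apply Lemma 8 to the constant sequence. We may now assume that $u$ is smooth, with $\|Du\|<\kappa$, on a neighbourhood $O$ of $K$.

*Step 3: choose a phase.* Write points of $\Pi$ as $c(t)+ye_2$, and put $\tau=t-\Lambda y^2$. Then $(\tau,y)$ are global smooth coordinates on $\Pi$. For large $\Lambda$, the compact set
$$P=\{\tau\ge0,\ t\le T\}$$
lies in $O$ and in the relative interior of $S$. It contains $p$, and $P\cap\{t=T\}\subset B(q,\delta)$.

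Let $e$ be the unit vector field in the direction of $\partial_y$ in the coordinates $(\tau,y)$. By Hahn–Banach and a partition of unity, there is a smooth $\nu:\Pi\to X^*$ with $|\nu|\le1$ and $\nu(e)>1-\kappa$. As a form on $\Pi$, we can write $\nu=b\,(dy-k\,d\tau)$ with $b>0$.

Cut $k$ off outside a neighbourhood of $P$. Let $\phi_0(\tau,y)$ be the value at time $0$ of the solution of $dy/d\tau=k$ through $(\tau,y)$. Then $d\phi_0=\lambda\,\nu|_\Pi$ near $P$, where $\lambda=\partial_y\phi_0/b>0$. Define
$$\phi(x)=\phi_0(\pi x)+\lambda(\pi x)\,\nu(\pi x)(x-\pi x).$$
At points of $P$ we then have $d\phi=\lambda\nu$ in $X^*$.

*Step 4: twist.* Since $\dim Y\ge2$, there is a periodic $C^1$ curve $\zeta:\mathbb R\to Y$ with $|\zeta'|\equiv1$. Indeed, for independent $y_1,y_2$, let $\zeta'(r)$ be the normalization of $y_1\cos r+y_2\sin r$. This has mean zero by symmetry. Put
$$u_M(x)=u(x)+\frac{1-3\kappa}{M\lambda(\pi x)}\,\zeta(M\phi(x)).$$
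On a small fixed neighbourhood of $P$ we have $|d\phi|\le(1+\kappa)\,\lambda\circ\pi$ and
$$Du_M=Du+(1-3\kappa)\,\zeta'(M\phi)\otimes\frac{d\phi}{\lambda\circ\pi}+O(1/M).$$
For large $M$ this gives $\|Du_M\|\le1-\kappa$ on that neighbourhood. It also gives
$$|Du_M\,e|\ge(1-3\kappa)(1-\kappa)-\kappa-O(1/M)>1-\delta\quad\text{on }P.$$
Since $u_M\to u$ uniformly on $P$, Lemma 8 gives a modification $u'$ equal to $u_M$ near $P$. Lemma 6 now yields:

> **(R)** If $\theta\le1-\delta$ and $v$ is a $\theta$-relaxation of $u'$ on $S$ with $v(p)\ne u'(p)$, then $v\ne u'$ somewhere in $S\cap B(q,\delta)$.

This holds even if $v$ takes values in a larger normed space containing $Y$.

**B. The Euclidean case of (L).** We fold a ribbon, as in Brehm's theorem [Br]. Choose $s\in(1-\delta,1)$ so that $u$ is $s$-Lipschitz on $[p,q]$. Approximate $u(te_1)$ by polygonal curves $\gamma$ of constant speed $s$, with the first and last edges prolonged. By Lemma 8 we may assume $u=\gamma\circ\ell$ near $[p,q]$.

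Let $t_1<\dots<t_k$ be the corners of $\gamma$. Let $I_0:\Pi\to Y$ be an affine $s$-isometry that agrees with $\gamma$ on its first edge. Let $R_i$ be the reflection in the hyperplane through $\gamma(t_i)$ that exchanges the incoming and outgoing directions, and put $I_i=R_iI_{i-1}$.

Then $I_i$ agrees with $\gamma$ on the edge after $t_i$. It agrees with $I_{i-1}$ on a line that crosses $\mathbb Re_1$ transversally at $t_ie_1$. In a thin strip around $\mathbb Re_1$ these lines are disjoint, so the $I_i$ form a piecewise $s$-isometric map $I$ there. Apply Lemma 8 to $I\circ\pi$. The resulting $u'$ is piecewise $s$-isometric on a thin rectangle $S$.

**C. Setting (J).** We use Wells's piecewise quadratic interpolant [We], which also underlies [LP]. Here is a short construction.

Let $u=\nabla F$ and $B=B(p,2|p-q|)$. Choose $s\in(1-\delta,1)$ with $E(u,3B)\le s$. The function $\Phi=F/(2s)+|x|^2/4$ is convex on $3B$ and has $1$-Lipschitz gradient there. For $a$ in a finite set $\mathcal N\subset B$, put $y_a=\nabla\Phi(a)$ and
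$$\ell_a(z)=\Phi(a)+\langle y_a,z-a\rangle+\tfrac12|y_a|^2,\qquad \psi=\max_{a\in\mathcal N}\ell_a.$$
Let $\tilde\Phi(x)=\min_z\{\psi(z)+\frac12|x-z|^2\}$ be the Moreau envelope of $\psi$. Each $x$ has a unique decomposition $x=z+y$ with $y\in\partial\psi(z)$. For this decomposition, $\tilde\Phi(x)=\psi(z)+\frac12|y|^2$ and $\nabla\tilde\Phi(x)=y$.

For $a,b\in\mathcal N$, the point $c=b-y_b+y_a$ lies in $3B$. Hence
$$\Phi(a)+\langle y_a,c-a\rangle\le\Phi(c)\le\Phi(b)+\langle y_b,c-b\rangle+\tfrac12|c-b|^2.$$
This rearranges to $\ell_a(b-y_b)\le\ell_b(b-y_b)$. So $y_b\in\partial\psi(b-y_b)$, and $\tilde\Phi$ has the same $1$-jet as $\Phi$ on $\mathcal N$.

Put $\tilde F=2s\tilde\Phi-\frac s2|x|^2$, so that $\nabla\tilde F(x)=s(y-z)$. The finitely many convex polyhedra
$$\{z:\ell_a(z)=\psi(z)\text{ for all }a\in I\}+\operatorname{conv}\{y_a:a\in I\},\qquad \emptyset\ne I\subset\mathcal N,$$
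cover $\mathbb R^n$. On each of them, increments of $z$ are orthogonal to increments of $y$. Thus $\nabla\tilde F$ is $s$-isometric on each polyhedron, and it is $s$-Lipschitz.

As $\mathcal N$ becomes dense, $\tilde F\to F$ in $C^1(B)$. Fix a smooth cutoff $0\le\chi\le1$, supported close to $[p,q]$ and equal to $1$ near a thin rectangle $S$. For dense enough $\mathcal N$, the gradient $u'$ of $F+\chi(\tilde F-F)$ is an $\varepsilon$-modification. It is piecewise $s$-isometric on $S$.

In cases B and C, Lemma 7 shows that any $v$ as in (R) is $\theta$-Lipschitz on $S$. Since $\theta<s$, the conclusion of (R) holds as well.

**D. Stability.** Suppose no $\eta$ works. Then there are maps $u_i\to u'$ uniformly on $S$, with $E(u_i,G)\le1$, and $\theta_i$-relaxations $v_i$ that violate the test. We may assume that they all violate the same condition and that $\theta_i\to\theta\le1-\delta$.

By splitting segments, each $v_i$ is $1$-Lipschitz on $S$. Each $v_i$ equals $u_i$ somewhere on $[p,q]$, since otherwise neither condition could fail. So the $v_i$ are uniformly bounded on $S$.

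Let $v$ be their pointwise limit along a free ultrafilter, with values in the ultrapower of $Y$. For finite-dimensional $Y$, this ultrapower is $Y$ itself. If $|v(x)-u'(x)|>3\rho>0$, then $v_i\ne u_i$ on $S\cap B(x,\rho)$ for a set of indices in the ultrafilter. So $v$ is $\theta$-Lipschitz there.

Thus $v$ is a $\theta$-relaxation of $u'$ on $S$, with $|v(p)-u'(p)|\ge\delta$. Either $v=u'$ on $S\cap B(q,\delta)$, or we are in the Euclidean case and $|v(p)-v(q)|\ge(\theta+\delta)|p-q|$. Both possibilities were excluded above. ∎

## 5. Unique continuation

**Proposition 10.** *Let $u_*$ be strict on an open set $G\subsetneq X$, and let $\varepsilon>0$. There is a map $u$ that agrees with $u_*$ off $G$, satisfies $|u-u_*|\le\varepsilon$ and $E(u,G)\le1$, and has the following property.*

**(UC)** *Let $v$ be a $\theta$-relaxation of $u$ on $G$ with $\theta<1$. If $W=\{v\ne u\}$ meets a component $D$ of $G$, then $W\cap D$ is dense in $D$. In the Euclidean case, moreover, $E(v,D)\le\theta$.*

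*Proof.* We first choose families $\mathcal T_2,\mathcal T_3,\dots$ of short pairs with two properties:

1. For each $j$, the segments of $\mathcal T_j$ have mutual distances at least $1/j$.
2. Every nonempty open set of short pairs meets infinitely many $\mathcal T_j$.

If $X$ is separable, let each $\mathcal T_j$ consist of one pair, running infinitely often through a countable dense set.

Otherwise $X$ is a Hilbert space of uncountable dimension $\mathfrak d$. Take a dense family of pairs $(p_\alpha,q_\alpha)_{\alpha<\mathfrak d}$. Recursively choose a unit vector $z_\alpha$ orthogonal to $p_\beta,q_\beta$ for $\beta\le\alpha$ and to $z_\beta$ for $\beta<\alpha$. Let $\mathcal T_j$ consist of the short pairs among $(p_\alpha+z_\alpha/j,\ q_\alpha+z_\alpha/j)$.

Start from $u_*$. At stage $j$, apply Lemma 9 with $\delta=1/j$ to each pair in $\mathcal T_j$, using modifications of size less than $\min\{2^{-j}\varepsilon,1/(3j)\}$. Their supports are uniformly separated, so together they give a strict map. Each application records a condition
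$$\max_S|\tilde u-u'|<\eta$$
on later maps $\tilde u$.

A thin enough neighbourhood of a given segment meets only finitely many sets $S$ from earlier stages. We can therefore make each modification so small that all earlier conditions persist. The maps converge uniformly. Their limit $u$ satisfies $E(u,G)\le1$, and it satisfies every recorded condition with $\le$ in place of $<$. Hence $u$ passes all the tests $(p,q,1/j)$ with $(p,q)\in\mathcal T_j$.

It remains to show that any map passing these tests satisfies (UC). Suppose $W$ meets $D$ but is not dense in it. By connectedness there is a short pair $(p_0,q_0)$ with $p_0\in W$ and $q_0\notin\overline W$. A nearby pair in $\mathcal T_j$, with $j$ large, violates (T1).

In the Euclidean case, let $(p_0,q_0)$ be any short pair with $p_0\in W$. Applying (T2) to approximating pairs gives $|v(p_0)-v(q_0)|\le\theta|p_0-q_0|$. Since $W$ is dense in $D$, we get $E(v,D)\le\theta$. ∎

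**Proof of Theorem 3(a).** Normalize $L=1$ and apply Proposition 10 with $G=\Omega$ and $u_*=g$. Suppose $v$ is a competitor in a nonempty open $V\Subset\Omega$ with $E(v,V)<1$. After adding a bump, $v\ne u$. By (UC), $\overline V$ contains a component of $\Omega$, which is impossible. So every competitor, including $u$ itself, has $E(v,V)\ge1\ge E(u,V)$. ∎

## 6. Separable domains

In this section $X$ is separable. Fix an open set $\Omega\subsetneq X$ and a map $g$.

For an open $G\subset\Omega$ and a map $f$ agreeing with $g$ off $\Omega$, let $\mathcal M(G,f)$ be the set of maps that agree with $f$ off $G$ and are minimal in each component of $G$. By (E2) and (E3), this set is nonempty, compact and convex. On each component $D$, all its elements have the same value $E(u,D)=L_D$. By (E2),
$$G'\subset G,\quad f'\in\mathcal M(G,f)\quad\Longrightarrow\quad\mathcal M(G',f')\subset\mathcal M(G,f).\tag{2}$$

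The averaging in the next proof is familiar from the study of stretch loci [GK].

**Lemma 11.** *There are an open set $G\subset\Omega$, a set $\mathcal M=\mathcal M(G,f)$, and $u_*\in\mathcal M$ such that:*

*(i) every $u\in\mathcal M$ is minimal in every connected open $V\subset\Omega$ that is not contained in $G$;*

*(ii) for every component $D$ of $G$, we have $L_D>0$ and $u_*/L_D$ is strict on $D$.*

*Proof.* Call a pair $(G,\mathcal M(G,f))$ *good* if it satisfies (i). Order the good pairs by inclusion in both entries. The pair $(\Omega,\mathcal M(\Omega,g))$ is good.

Given a chain $(G_i,\mathcal M_i)$, use compactness to choose $f\in\bigcap\mathcal M_i$, and put $G=\operatorname{int}\bigcap G_i$. By (2), $\mathcal M(G,f)\subset\mathcal M_i$ for all $i$. An open set not contained in $G$ fails to be contained in some $G_i$. So $(G,\mathcal M(G,f))$ is a good lower bound. By Zorn's lemma there is a minimal good pair $(G,\mathcal M)$.

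Let $G'$ be its *slack set*: the union of all open balls $B$, each contained in some component $D$ of $G$, for which some $u_B\in\mathcal M$ has $E(u_B,B)<L_D$. Countably many such balls $B_1,B_2,\dots$ cover $G'$. Put $u_*=\sum_i2^{-i}u_{B_i}\in\mathcal M$. If $G'$ is empty, take any $u_*\in\mathcal M$. On each $B_i$ we have $E(u_*,B_i)<L_D$.

We claim that $(G',\mathcal M(G',u_*))$ is good. Let $u\in\mathcal M(G',u_*)\subset\mathcal M$, and let $V\subset\Omega$ be connected and open with $V\not\subset G'$. If $V\not\subset G$, then $u$ is minimal in $V$. Otherwise $V$ lies in a component $D$ of $G$. A competitor $v$ with $E(v,V)<E(u,V)\le L_D$ would belong to $\mathcal M$ and would force $V\subset G'$. This proves the claim.

By minimality $G'=G$, which gives (ii). ∎

**Proposition 12.** *There is a map $u$ agreeing with $g$ off $\Omega$ such that*
$$E(u,V)\le E(v,V^*)$$
*for every open $V\subset\Omega$ and every competitor $v$ in $V$. Here $V^*=V$ in the Euclidean case, and $V^*=\Omega\cap\operatorname{int}\overline V$ otherwise.*

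*Proof.* Take $G,\mathcal M,u_*$ from Lemma 11. Apply Proposition 10 to $u_*/L_D$ in each component $D$, scale back, and glue. This gives $u\in\mathcal M$.

Suppose the inequality fails. Then $E(v,V^*)<E(u,V_0)$ for some component $V_0$ of $V$. After adding a bump, we may assume $v\not\equiv u$ in $V_0$. Let $v_0$ equal $v$ on $V_0$ and $u$ elsewhere.

By (i), $V_0$ lies in a component $D$ of $G$. Since $E(v_0,V_0)<L_D$, property (UC) applies to $v_0/L_D$. In the Euclidean case it gives $E(v_0,D)<L_D$.

In the other cases, (UC) shows that $V_0$ is dense in $D$. Hence $D\subset V^*$ and $V\cap D=V_0$. So $v_0=v$ on $D$, and again $E(v_0,D)\le E(v,V^*)<L_D$.

In either case this contradicts the minimality of $u$ in $D$. ∎

This proves Theorem 3(b) and the first assertion of Theorem 3(c).

**Proof of Theorem 2.** Apply Proposition 12 in setting (L), with $\Omega=X\setminus A$ and $g$ any Lipschitz extension of $f$. Let $v$ be a competitor in $V$, and put $L=\operatorname{Lip}(v,V)$. By continuity, $v$ is $L$-Lipschitz on $\overline V$. Hence $E(u,V)\le E(v,V^*)\le L$ and $\operatorname{Lip}(u,\partial V)\le L$. By (1), $\operatorname{Lip}(u,V)\le L$.

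For the last assertion, extend $u|_{\partial V}$ with loss at most $K$, and glue to obtain a competitor. ∎

**Proof of Theorem 4.** Apply Proposition 12 in setting (J), with $\Omega=\mathbb R^n\setminus A$ and $g$ the gradient of a minimal extension. Write $u=\nabla F$. The case $V=\Omega$ and (E2) show that $F$ is again a minimal extension.

Given $V$, let $H$ attain the minimum $L=\Gamma^1(F,\partial V)$. Gluing $H$ in $V$ to $F$ outside $V$ gives a competitor, so $E(\nabla F,V)\le L$. Gluing $F$ in $V$ to $H$ outside $V$ then gives a function with $L$-Lipschitz gradient. Thus $\Gamma^1(F,V)\le L$. The reverse inequality follows by continuity. ∎

## 7. Hilbert spaces

Now let $X,Y$ be arbitrary Hilbert spaces. We use Kirszbraun's theorem freely. The next lemma replaces the countable covering in Lemma 11. It uses a form of the Fitzpatrick function, as in the proof of Kirszbraun's theorem in [RS].

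Let $f$ be $1$-Lipschitz on a nonempty bounded set $A\subset X$. Put
$$\psi(x,y)=\sup_{a\in A}\big(|y-f(a)|^2-|x-a|^2\big),\qquad G(f)=\{x:\psi(x,y)<0\text{ for some }y\}.$$
The function $\psi$ is Lipschitz on bounded sets, so $G(f)$ is open. Moreover, $\psi(x,y)+|x|^2-|y|^2$ is convex.

**Lemma 13.** *(i) All $1$-Lipschitz extensions of $f$ coincide off $G(f)$.*

*(ii) For each $x\in G(f)$ there are two $1$-Lipschitz extensions that are constant near $x$, with different values at $x$.*

*(iii) Some $1$-Lipschitz extension is strict on $G(f)$.*

*Proof.* (i) If two extensions take values $y\ne y'$ at $x$, then $\psi(x,\frac{y+y'}2)\le-\frac14|y-y'|^2$.

(ii) Suppose $\psi(x,y)<0$. For every $y'$ near $y$, the map equal to $f$ on $A$ and to $y'$ on a small ball around $x$ is $1$-Lipschitz. Extend it to $X$.

(iii) For $w\in X$, put $\Theta_w(x,y)=\psi(x,y)+2|x-w|^2$. Since $\Theta_w-|x|^2-|y|^2$ is convex and continuous, $\Theta_w$ has a unique minimizer $(x_w,y_w)$, and
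$$\Theta_w(x,y)\ge\Theta_w(x_w,y_w)+|x-x_w|^2+|y-y_w|^2.\tag{3}$$
Apply (3) for $w$ at the minimizer for $w'$, and conversely. Adding the two inequalities gives
$$|y_w-y_{w'}|^2\le2\langle x_w-x_{w'},w-w'\rangle-|x_w-x_{w'}|^2\le|w-w'|^2.$$
Next apply (3) at $(a,f(a))$, where $\psi=0$, and use $\psi(x_w,y_w)\ge|y_w-f(a)|^2-|x_w-a|^2$. This gives
$$|y_w-f(a)|^2\le|w-a|^2-|x_w-w|^2.$$
So $\psi(w,y_w)<0$ if $x_w\ne w$. If $x_w=w$, then $y_w$ minimizes $\psi(w,\cdot)$. In both cases, $\psi(w,y_w)<0$ for $w\in G(f)$.

The open sets $G_i=\{w:|w|<i,\ \psi(w,y_w)<-1/i\}$ therefore cover $G(f)$. For $s_i<1$ close to $1$, the map equal to $f$ on $A$ and to $w\mapsto s_iy_w$ on $G_i$ is $1$-Lipschitz. Extend it to a $1$-Lipschitz map $f_i$ on $X$, and take $\sum_i2^{-i}f_i$. ∎

**Lemma 14.** *Let $v$ be $1$-Lipschitz near $z$, and $\theta$-Lipschitz on an open ball $B$ with $z\in\partial B$, where $\theta<1$. Then $z\in G(v|_{\partial B(z,r)})$ for all small $r>0$.*

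*Proof.* Normalize $z=0$ and $v(0)=0$. Let $\xi$ be the inner unit normal of $B$ at $0$. Fix $\rho>0$ with $\theta'=\theta(1+2\rho)+2\rho<1$.

Let $r$ be small. If $|a|=r$ and $\langle a,\xi\rangle\ge-\rho r$, then $a+2\rho r\xi\in B$, and so $|v(a)|\le\theta'r$. For the other points of the sphere, $|v(a)|\le r$. Let $\psi$ be the function associated with $v|_{\partial B(0,r)}$. For small $t>0$,
$$\psi(t\xi,0)\le\max\{-(1-\theta'^2)r^2+2tr,\ -2t\rho r\}=-2t\rho r.$$
Also $\psi(-t\xi,v(-t\xi))\le0$. Convexity of $\psi+|x|^2$ now gives
$$\psi\big(0,\tfrac12v(-t\xi)\big)\le-t\rho r+t^2<0$$
for small $t$. ∎

We also need touching balls. Let $U$ be a nonempty proper open subset of a connected open set $\Omega$. Then **some open ball in $U$ has a boundary point in $\Omega\cap\partial U$.** Indeed, by Stechkin's theorem [St], the points that have a nearest point in a given nonempty closed subset of a Hilbert space are dense. Apply this to $X\setminus U$, choosing the centre in $U$ close to a point of $\Omega\cap\partial U$.

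**Proof of Theorem 1.** Let $\Omega$ be a component of $X\setminus A$. If $f$ is constant on $\partial\Omega$, extend it by that constant. Otherwise normalize $\operatorname{Lip}(f,\partial\Omega)=1$, and let $g$ be a $1$-Lipschitz extension of $f|_{\partial\Omega}$ to $X$.

We construct a $1$-Lipschitz map $u$, equal to $g$ off $\Omega$, such that
$$\operatorname{Lip}(u,\partial V)=1\quad\text{for every nonempty open }V\subset\Omega.\tag{4}$$
This suffices. After gluing over all components, the inclusions $\partial(V\cap\Omega)\subset\partial V$ give $E(u,V)\le\operatorname{Lip}(u,\partial V)$ for every open $V\subset X\setminus A$. The theorem then follows from (1).

*Construction.* Put $\theta_k=1-1/k$. Consider the open sets $O\subset\Omega$ in which $g$ has a competitor $v$ with $E(v,O)\le\theta_k$. By (E1) and (E3), this family is closed under unions of chains. Choose a maximal member $O_k$ and a corresponding competitor $g_k$. By (E2), $g_k$ is $1$-Lipschitz.

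For each integer $R$ with $\Omega_R=\Omega\cap B(0,R)\ne\emptyset$, put
$$G_{k,R}=\Omega_R\cap G(g_k|_{\partial\Omega_R}).$$
By Lemma 13 and gluing, there is a $1$-Lipschitz map $g_{k,R}$ that is strict on $G_{k,R}$ and equals $g_k$ elsewhere.

Let $G$ be the union of all the sets $O_k$ and $G_{k,R}$. Let $u_*$ be a convex combination, with positive weights, of the countably many maps $g_k$ and $g_{k,R}$. It is strict on $G$ and equals $g$ off $G$. Let $u$ be the map given by Proposition 10.

*Verification of (4).* Suppose $\operatorname{Lip}(u,\partial V)<1$. Kirszbraun's theorem and a bump give a competitor $v\ne u$ in $V$ with $\operatorname{Lip}(v,\overline V)\le\theta_k$ for some $k$. Put
$$W=\{v\ne u\},\qquad U=\Omega\cap\operatorname{int}\overline W.$$
Then $\emptyset\ne W\subset U$, and $v$ is $\theta_k$-Lipschitz on $\overline U$. Since $\operatorname{Lip}(v,\partial\Omega)=1$, we have $U\ne\Omega$.

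By (UC), the set $G\cap\overline W$ is open, so $\partial U$ does not meet $G$. Hence $v=u=g=g_k$ on $\partial U$, and $O_k\setminus U$ is open. Gluing $v$ on $U$ to $g_k$ elsewhere gives a competitor for $g$ in $U\cup O_k$, with $E\le\theta_k$ on that set. By maximality, $U\subset O_k$.

Choose an open ball in $U$ with a boundary point $z\in\Omega\cap\partial U$. The map $g_k$ is $\theta_k$-Lipschitz on this ball. By Lemmas 14 and 13(ii), there are two $1$-Lipschitz maps that equal $g_k$ outside a small ball around $z$ and differ at $z$. By Lemma 13(i), $z\in G_{k,R}$ for large $R$. This contradicts $\partial U\cap G=\emptyset$. ∎

**End of the proof of Theorem 3(c).** Let $\Omega$ be connected and put $\mathcal M=\mathcal M(\Omega,g)$. The case $L_\Omega=0$ is trivial, so normalize $L_\Omega=1$.

Let $G$ be the slack set of $\mathcal M$. As in the proof of Lemma 11, some $u_*\in\mathcal M$ is strict on $G$. Convex combinations with $u_*$ show that the maps strict on $G$ are dense in $\mathcal M$. By Lemma 9, each test is therefore passed on a dense open subset of $\mathcal M$. Proposition 10 uses only countably many tests here, so (UC) holds on a residual subset.

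Suppose $u\in\mathcal M$ satisfies (UC) but is not minimal in some open $V\subset\Omega$. We may take $V$ connected, with a competitor $v\ne u$ such that $E(v,V)<1$. Then $v\in\mathcal M$, so $V$ lies in a component $D$ of $G$. By (UC), $E(v,D)<1$. In particular $D\ne\Omega$.

Choose a ball in $D$ with a boundary point $z\in\Omega\cap\partial D$. By Lemmas 14 and 13(ii), some element of $\mathcal M$ is constant near $z$. Then $z\in G$, which is impossible for a boundary point of a component of $G$. ∎
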